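\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,enumitem}
\setenumerate[1]{label=(\roman*)}

\newcommand\Q{{\mathbb Q}}
\newcommand\R{{\mathbb R}}
\newcommand\C{{\mathbb C}}
\newcommand\Z{{\mathbb Z}}
\newcommand\N{{\mathbb N}}
\newcommand\K{{\mathbb K}}
\newcommand\cX{{\mathcal X}}
\newcommand\m{{\mathfrak m}}
\DeclareMathOperator{\inn}{inn}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\MHM}{MHM}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\keywords{Complex Singularities, Lipschitz Geometry, Inner Metric, Metric Tangent Cones, Weight Filtration, Dual Complexes}
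\subjclass{Primary 32S35; Secondary 14B05, 13A30, 32S60}

\begin{document}

\title[Inner geometry and weights]{On the inner geometry and the weights of complex singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the inner Lipschitz geometry of complex germs of arbitrary dimension.
We prove that an inner bilipschitz homeomorphism between isolated singularities preserves the weight filtration on the cohomology of their links, which is not a topological invariant from dimension three on.
For arbitrary singularities, the inner geometry determines the dimensions of the graded pieces of the weight filtration, both for links and for compact algebraic varieties.
The proofs rest on an algebraic description of the metric tangent cone.
In particular, the inner geometry of an isolated singularity determines the rational cohomology ring of the dual complex of a resolution.
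\end{abstract}

\maketitle

\section{Introduction}

There are two ways of measuring distances on a complex germ $(X,0)\subset(\C^n,0)$.
The \emph{outer metric} is the restriction of the Euclidean distance, while the \emph{inner metric} $d_{\inn}$ is the infimum of the lengths of paths in $X$.
Up to bilipschitz homeomorphism, neither depends on the embedding.
The outer geometry determines the inner one, which in turn determines the topology.
The inner geometry is usually much poorer than the outer one: it does not distinguish a cuspidal curve from a line.

For a normal surface germ, the topology already determines the dual graph of the minimal good resolution, by a theorem of Neumann \cite{Neumann}.
The inner geometry was classified by Birbrair, Neumann, and Pichon \cite{BNP}, and the classification was recently extended to non-isolated singularities by Cherik \cite{Cherik}.
When the germ is \emph{Lipschitz Normally Embedded} (LNE), meaning that its two metrics are equivalent, Belotto da Silva, Fantini, and Pichon \cite{BFP} showed that the graph also determines the combinatorics of the blowup of the maximal ideal and of the Nash transform.

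Much of this picture is lost in higher dimension.
Birbrair, Fernandes, Sampaio, and Verbitsky \cite{BFSV} found bilipschitz equivalent LNE cones of dimension three with different multiplicities, and the bases of bilipschitz equivalent cones need not be homeomorphic \cite{Cones}.
Neumann's theorem fails too, even in its cohomological form.
The genera and the cycles of a resolution graph are generalized by the \emph{weight filtration} on the cohomology of the link, whose lowest step is the cohomology of the dual complex of a resolution (see \cite{ABW,Payne}).
Parts of the weight filtration of a compact variety are constrained by topology \cite{McCrory,Weber}, but Steenbrink and Stevens \cite{SS} showed that in dimension three it is not a topological invariant, either for links or for compact varieties.

In this paper we show that the inner metric recovers the weights, in every dimension and codimension.
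$$\diamond$$

By a \emph{variety} we mean a reduced, possibly reducible, complex algebraic variety.
All germs are germs of varieties of positive dimension; by \cite[Theorem~3.8]{Artin} this includes every isolated analytic singularity.
Cohomology has rational coefficients.
The cohomology $H^j(L)$ of the link $L$ of $(X,0)$ is that of a small punctured neighborhood of $0$.
It carries a mixed Hodge structure, and so does the intersection cohomology $IH^j(L)$ when $X$ is equidimensional \cite{DS}.
We write $W$ for weight filtrations.
We call \emph{inner equivalence} a homeomorphism which is bilipschitz for the inner metrics near every point.
It is not required to be subanalytic.

\begin{theorem}\label{thm:main}
Let $h\colon(X,0)\to(X',0)$ be an inner equivalence between germs with links $L$ and $L'$.
\begin{enumerate}
\item\label{main1} If $X$ is equidimensional, then $h^*\big(W_kIH^j(L')\big)=W_kIH^j(L)$ for all $j$ and $k$.
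In particular, if moreover the singularities are isolated, then
\[
h^*\big(W_kH^j(L')\big)=W_kH^j(L).
\]
\item\label{main2} For arbitrary singularities, $\dim\Gr^W_kH^j(L)=\dim\Gr^W_kH^j(L')$ for all $j$ and $k$.
\end{enumerate}
Let now $h\colon X\to X'$ be an inner equivalence between compact varieties.
\begin{enumerate}[resume]
\item\label{main3} If $h$ maps a closed subvariety $Y$, possibly empty, onto a closed subvariety $Y'$, then for all $j$ and $k$ we have
\[
\dim\Gr^W_kH^j(X,Y)=\dim\Gr^W_kH^j(X',Y').
\]
\item\label{main4} If $X$ and $X'$ are equidimensional with isolated singularities, then $h^*\big(W_kH^j(X')\big)=W_kH^j(X)$ for all $j$ and $k$.
\end{enumerate}
\end{theorem}

Parts \ref{main2} and \ref{main3} are only numerical: we do not know whether $h^*$ itself preserves the filtrations in that generality.

Our second result is the geometric input of the first.
The \emph{metric tangent cone} of $(X,0)$ is the pointed Gromov--Hausdorff limit of $(X,r^{-1}d_{\inn},0)$ as $r\to0$.
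It exists by work of Bernig and Lytchak \cite{BL}, and for normal surfaces it was described in \cite[Theorem~9.1]{BNP} as a branched cover of the usual tangent cone.
Let $\m$ be the maximal ideal of $(X,0)$ and set $\bar\nu(a)=\lim_k\ord_\m(a^k)/k$.
Following Rees and Lejeune-Jalabert--Teissier \cite{LJT}, consider the graded ring of $\bar\nu$, and set
\[
T(X,0)=\Spec\bigoplus_{\alpha\geq0}\{\bar\nu\geq\alpha\}/\{\bar\nu>\alpha\}.
\]
This is a weighted homogeneous affine variety.
If $X$ is normal, then its quotient by $\C^*$ away from the vertex is the reduced exceptional divisor of the normalized blowup of $\m$.
We call the irreducible components of that divisor the \emph{$\mathcal L$-divisors} of $(X,0)$.
For surfaces they correspond to the $\mathcal L$-nodes of \cite{BFP}.

\begin{theorem}\label{thm:cone}
The metric tangent cone of a germ $(X,0)$ is homeomorphic to the algebraic variety $T(X,0)$.
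If two germs are inner equivalent, then the associated varieties are homeomorphic by a map preserving the vertices.
\end{theorem}

In terms of resolutions, the two theorems give the following substitute for the dual graph and its $\mathcal L$-nodes.

\begin{corollary}\label{cor:resolution}
The inner geometry of a normal germ $(X,0)$ determines:
\begin{enumerate}
\item\label{cor1} the number of its $\mathcal L$-divisors, the collections of them which have a common point, and the intersection Betti numbers of each of them.
\end{enumerate}
If the singularity is isolated and $E=\bigcup E_v$ is the exceptional divisor of a good resolution, then it also determines:
\begin{enumerate}[resume]
\item\label{cor2} the rational cohomology ring of the dual complex of $E$, and the dimensions of the spaces $\Gr^W_kH^j(E)$ for $k<j$;
\item\label{cor3} the integer $\sum_v\chi\big(E_v\smallsetminus\bigcup_{v'\neq v}E_{v'}\big)$.
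\end{enumerate}
\end{corollary}

Let us describe the proof of Theorem~\ref{thm:main}.
We rescale $h$ and pass to the limit, as was done in \cite{BL} and by Sampaio \cite{Sampaio} for the outer metric.
This identifies the nearby cycles of the degenerations of $X$ to $T(X,0)$ and of $X'$ to $T(X',0)$ (Sections~\ref{sec:cone} and \ref{sec:sp}).
The weights are governed by the monodromies of these degenerations, which come from the circle actions on the two cones.
The difficulty is that the limit of $h$ need not respect the circle actions, as the examples of \cite{BFSV} show.
We overcome it in Section~\ref{sec:lemma}: each monodromy is central among all the endomorphisms of the nearby cycles, and the Hodge--Riemann relations then force the two monodromies to define the same filtration.
The proofs are completed in Section~\ref{sec:end}.

\section{The metric tangent cone}\label{sec:cone}

In this section we prove Theorem~\ref{thm:cone}, in a more precise form that we will need later.

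\medskip

We may assume that $X$ is closed in $\C^n$, with coordinate ring $A$, and that all its irreducible components contain $0$.
By Rees's valuation theorem (see \cite[Chapter~10]{SH}), there is an integer $e>0$ such that $\bar\nu$ takes its finite values in $\frac1e\Z$, and $\bar\nu(a)\geq k$ if and only if $a$ is integral over $\m^k$.
Set
\[
I_k=\{a\in A\,|\,\bar\nu(a)\geq k/e\},\qquad R=\bigoplus_{k\in\Z}I_k\,s^{-k}\subset A[s,s^{-1}],\qquad\cX=\Spec R.
\]
The ring $R$ is integral over its subring $A[s,\m s^{-e}]$ and has the same total ring of fractions, so it is finite over it.
We obtain a finite morphism
\[
(\pi,s)\colon\cX\to\C^n\times\C,\qquad\pi=s^{-e}x,
\]
and a morphism $q\colon\cX\to X$.
The fiber of $s$ over $0$ is $T=T(X,0)$, and it is \emph{reduced} because $\bar\nu(a^k)=k\bar\nu(a)$.
Its complement is $X\times\C^*$, and $q(T)=\{0\}$.
The grading gives an action of $\C^*$ on $\cX$, which on $X\times\C^*$ only moves the second factor.
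It contracts $T$ to its vertex $o$, the only point of $T$ where $\pi$ vanishes.
Replacing $e$ by a multiple amounts to adjoining a root of $s$ to $R$.
This changes neither $T$ nor the Milnor fibers of $s$, and it replaces their monodromy by a power.

For real $s>0$ we write $X_s=X\times\{s\}$.
The map $\pi$ identifies $X_s$ with $s^{-e}X$, whose inner metric is $d_s=s^{-e}d_{\inn}$.

\begin{lemma}\label{lem:connected}
The Milnor fiber of $s$ at any point $p$ of $T$ is nonempty and connected.
\end{lemma}

\begin{proof}
It is nonempty since $s$ is not a zero divisor.
After enlarging $e$, the monodromy fixes each of its connected components.
If there were several, then there would be a nonconstant germ at $p$ of a locally constant function $u\colon\cX\smallsetminus T\to\{0,1\}$.
Being bounded, $u$ lies in the normalization of the analytic local ring $\mathcal O$ of $\cX$ at $p$.
The finite module $(\mathcal O+\mathcal Ou)/\mathcal O$ is supported on $T$, so $a=s^ku$ lies in $\mathcal O$ for some $k\geq0$, which we take minimal.
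If $k>0$, then $a^2=s^ka$ shows that $a$ vanishes on $T$.
As $T$ is reduced, $s$ divides $a$, contradicting minimality.
Hence $u$ is an idempotent of the local ring $\mathcal O$, and is constant.
\end{proof}

We will use the following uniform bound on semialgebraic sets \cite[Theorem~4.12]{YC}.
There is a constant $C$ such that, for every Euclidean ball $B$ of radius $r$, two points in the same connected component of $X\cap B$ are joined in $X$ by a path of length at most $Cr$.
Together with the local conic structure, it gives
\begin{equation}\label{eq:radial}
|x|\leq d_{\inn}(0,x)\leq C|x|\qquad\text{for $x\in X$ near $0$.}
\end{equation}
The next lemma says that the topology of $\cX$ records exactly which points are close for the rescaled inner metrics.

\begin{lemma}\label{lem:close}
Let $p$ be a point of $T$.
\begin{enumerate}
\item\label{close1} For every $\epsilon>0$ there is a neighborhood $V$ of $p$ in $\cX$ such that $V\cap X_s$ has $d_s$-diameter at most $\epsilon$ for all $s>0$.
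\item\label{close2} For every neighborhood $V$ of $p$ there are a neighborhood $V'$ of $p$ and $\epsilon>0$ such that, if $a\in V'\cap X_s$ and $b\in X_s$ satisfy $d_s(a,b)<\epsilon$, then $b\in V$.
\end{enumerate}
In particular, if $s_i\to0$ and $a_i,b_i\in X_{s_i}$ converge to points $a,b$ of $T$, then $a=b$ if and only if $d_{s_i}(a_i,b_i)\to0$.
\end{lemma}

\begin{proof}
For \ref{close1}, choose a Milnor ball $B$ at $p$ whose image under $\pi$ lies in a ball of radius $\epsilon/C$.
By Lemma~\ref{lem:connected} there is $\delta>0$ such that $B\cap X_s$ is connected for $0<s<\delta$.
The uniform bound, which is invariant under rescaling, shows that $V=B\cap\{|s|<\delta\}$ works.

For \ref{close2}, since $(\pi,s)$ is finite we can choose $\epsilon$ and $\delta$ such that the set $\{|\pi-\pi(p)|<2\epsilon,\ |s|<\delta\}$ is a disjoint union of two open sets $V_0$ and $V_1$, with $p\in V_0\subset V$.
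Set $V'=V_0\cap\{|\pi-\pi(p)|<\epsilon\}$.
A path in $X_s$ which starts in $V'$ and has length less than $\epsilon$ stays in $V_0\cup V_1$, and hence in $V_0$.
\end{proof}

Let now $h\colon\Omega\to\Omega'$ be an inner bilipschitz homeomorphism between small open neighborhoods of $0$ in $X$ and $X'$, with $h(0)=0$.
We choose the same $e$ for both germs and mark with a prime the objects attached to $X'$.

\begin{proposition}\label{prop:limit}
There is a sequence $s_i>0$ decreasing to $0$ such that the maps $h_i(x,s_i)=(h(x),s_i)$ extend to a homeomorphism
\[
\widehat h\colon\ T\cup\bigcup_i\Omega\times\{s_i\}\longrightarrow T'\cup\bigcup_i\Omega'\times\{s_i\}
\]
between these subspaces of $\cX$ and $\cX'$.
It restricts to a homeomorphism $h_0\colon(T,o)\to(T',o')$.
\end{proposition}

\begin{proof}
Start from any sequence decreasing to $0$.
After extraction, the graphs of the $h_i$ converge in the sense of Kuratowski to a closed set $\Gamma\subset T\times T'$.
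This means that every point of $\Gamma$ is the limit of a sequence $\big(a_i,h_i(a_i)\big)$, and that every cluster point of such a sequence lies in $\Gamma$.

By \eqref{eq:radial}, the functions $|\pi|$ and $|\pi'\circ h_i|$ are comparable, uniformly in $i$.
Every point of $T$ is a limit of points $a_i\in X_{s_i}$ by Lemma~\ref{lem:connected}, and the $h_i(a_i)$ then have a cluster point because $(\pi',s)$ is proper.
Thus $\Gamma$ projects onto $T$, and likewise onto $T'$.
The $h_i$ are uniformly bilipschitz for the metrics $d_{s_i}$ and $d'_{s_i}$, so the last assertion of Lemma~\ref{lem:close} shows that $\Gamma$ is the graph of a bijection $h_0$.

The resulting bijection $\widehat h$ has a closed graph, and $|\pi'\circ\widehat h|$ is comparable to $|\pi|$.
By properness, $\widehat h$ and its inverse are continuous, and $h_0(o)=o'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cone}]
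Only the first assertion remains.
Fix a sequence $s_i\to0$ and a nonprincipal ultrafilter $\omega$ on $\N$.
The metric tangent cone is the ultralimit of the pointed spaces $(X_{s_i},d_{s_i},0)$, that is, the space of sequences $a_i\in X_{s_i}$ at bounded distance from the origin, modulo $\lim_\omega d_{s_i}(a_i,b_i)=0$.
By \eqref{eq:radial}, such a sequence is relatively compact in $\cX$, so it has an $\omega$-limit in $T$.
This defines a map from the metric tangent cone to $T$.
It is well defined and continuous by Lemma~\ref{lem:close}.\ref{close2}, surjective by Lemma~\ref{lem:connected}, and injective with continuous inverse by Lemma~\ref{lem:close}.\ref{close1}.
\end{proof}

\begin{remark}
If $(X,0)$ is LNE, then Lemma~\ref{lem:close} shows that $\pi$ is injective on $T$.
Thus $T$ is homeomorphic to the usual tangent cone in this case.
\end{remark}

\section{Specialization to the metric tangent cone}\label{sec:sp}

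In this section we adapt Verdier's specialization functor \cite{Verdier} to the family $\cX$, and we show that it is compatible with inner equivalences.
We refer to \cite{BBD,KS} for constructible and perverse sheaves.

\medskip

For a constructible complex $K$ on $X$, let $\Sp K$ be the complex of nearby cycles of $q^*K$ along $s$.
Concretely, if $u\colon X\times\R_{>0}\to\cX$ is the inclusion, then
\[
\Sp K=(Ru_*u^*q^*K)|_T,
\]
and its stalk at $p$ is the cohomology of the Milnor fiber at $p$ with coefficients in $K$.
The functor $\Sp$ preserves perversity.
The Milnor fiber at $o$ is the intersection of $X$ with a small ball centered at $0$.
Therefore the natural morphism $(q^*K)|_T\to\Sp K$ induces an isomorphism
\begin{equation}\label{eq:stalk}
K_0\xrightarrow{\ \sim\ }(\Sp K)_o.
\end{equation}

\begin{lemma}\label{lem:central}
The monodromy of $\Sp K$ commutes with every endomorphism of $\Sp K$ in the derived category of sheaves on $T$.
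\end{lemma}

\begin{proof}
The group $\R$ acts on $\cX$ through the unit circle of $\C^*$.
This action lifts to the product of $X$ with the universal cover of $\C^*$, where $2\pi$ acts as a generator of the deck group, and the pullback of $K$ is equivariant.
Hence, if $a,p\colon\R\times T\to T$ denote the action and the projection, there is an isomorphism $\phi\colon a^*\Sp K\to p^*\Sp K$ which is the identity over $0$ and is the monodromy, or its inverse, over $2\pi$.
Let $f$ be an endomorphism of $\Sp K$.
The morphisms $\phi\circ a^*f\circ\phi^{-1}$ and $p^*f$ agree over $0$.
As $p^*$ is fully faithful, they are equal, and we conclude by restricting them over $2\pi$.
\end{proof}

Let $\K$ be the ultrapower of $\Q$ along a nonprincipal ultrafilter $\omega$.
It is a field, and a localization of the ring $\Q^\N$.
Let $h$ and $h_0$ be as in Proposition~\ref{prop:limit}.

\begin{proposition}\label{prop:sp}
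Let $K$ and $K'$ be constructible complexes on $X$ and $X'$.
Every isomorphism $\alpha\colon K|_\Omega\to h^*K'$ induces an isomorphism
\[
\Sp K\otimes\K\xrightarrow{\ \sim\ }h_0^*\Sp K'\otimes\K,
\]
whose stalk at $o$ is identified by \eqref{eq:stalk} with $\alpha_0\otimes\K$.
\end{proposition}

\begin{proof}
Let $v$ be the inclusion of $\bigcup_iX_{s_i}$ in $\cX$ and set $\Sp^\flat K=(Rv_*v^*q^*K)|_T$.
This is a complex of $\Q^\N$-modules, where a sequence acts on $X_{s_i}$ through its $i$-th term.
Restriction from $X\times\R_{>0}$ gives a morphism $\Sp K\to\Sp^\flat K$, and therefore a morphism
\begin{equation}\label{eq:flat}
\Sp K\otimes_\Q\K\longrightarrow\Sp^\flat K\otimes_{\Q^\N}\K.
\end{equation}
Let $B$ be a Milnor ball at $p\in T$ and let $\delta$ be small.
The cohomology of $Rv_*v^*q^*K$ on $B\cap\{|s|<\delta\}$ is $\prod_{s_i<\delta}H^*(B\cap X_{s_i},K)$.
By the fibration theorem \cite{Le}, restriction identifies each factor with the finite-dimensional space $H^*(\Sp K)_p$.
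It follows that \eqref{eq:flat} is an isomorphism on stalks.

The homeomorphism $\widehat h$ satisfies $q'\circ\widehat h=h\circ q$.
Together with $\alpha$, it therefore gives a $\Q^\N$-linear isomorphism $\Sp^\flat K\simeq h_0^*\Sp^\flat K'$, compatible with the natural morphisms from $(q^*K)|_T$ and $(q'^*K')|_{T'}$.
The proposition follows.
\end{proof}

The homeomorphisms $h$ and $h_0$ need not map subvarieties to subvarieties.
The following variant of the topological invariance of intersection cohomology \cite{GM} lets us compare perverse sheaves nonetheless.

\begin{lemma}\label{lem:perverse}
Let $Z$ be a topological space identified in two ways with an open subset, for the Euclidean topology, of a variety.
If a complex on $Z$ is constructible for both structures, then its perverse truncations for the two structures coincide.
In particular, the complexes which are perverse for both structures form an abelian category $\mathcal B$ whose objects have finite length, and kernels and images in $\mathcal B$ can be computed for either structure.
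\end{lemma}

\begin{proof}
We claim that $\Hom(A,B)=0$ if $A\in{}^pD^{\leq0}$ for one structure and $B\in{}^pD^{\geq1}$ for the other.
By d\'evissage we may assume that $A=u_!F[a]$ and $B=Ru'_*F'[-b]$.
Here $u$ and $u'$ are the inclusions of smooth strata $S$ and $S'$ for the respective structures, of complex dimensions $m$ and $m'$, the sheaves $F$ and $F'$ are local systems, $a\geq m$, and $b\geq1-m'$.
By Poincar\'e--Verdier duality on $S'$, the space $\Hom(A,B)$ is dual to
\[
H_c^{2m'+a+b}(S\cap S',F\otimes F'^\vee).
\]
The set $S\cap S'$ is locally closed in a manifold of real dimension $2\min(m,m')$, while $2m'+a+b>m+m'$.
This proves the claim.

Let $K$ be constructible for both structures, with truncations $\tau_{\leq0}K$ and $\tau'_{\leq0}K$.
By the claim, each of the morphisms $\tau_{\leq0}K\to K$ and $\tau'_{\leq0}K\to K$ factors uniquely through the other.
The two truncations are therefore canonically isomorphic.
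The last assertion follows by applying this to cones of morphisms.
\end{proof}

\section{A lemma on central endomorphisms}\label{sec:lemma}

In this section we prove that inner equivalences preserve the weights of the stalks of pure Hodge modules.
We use Saito's theory \cite{Saito88,Saito90}, in which our pure Hodge modules are always polarizable.
We denote a mixed Hodge module and its underlying perverse sheaf by the same letter, and $\Hom$ and $\End$ always refer to perverse sheaves.

\medskip

Let $P$ be a pure Hodge module of weight $w$ on $X$.
We enlarge $e$ so that the monodromy of $\Sp P$ is unipotent, and we denote its logarithm by $N$.
Recall that the \emph{monodromy filtration} of $N$ is the unique finite increasing filtration $M$ such that $NM_k\subset M_{k-2}$ and $N^k\colon\Gr^M_k\to\Gr^M_{-k}$ is an isomorphism for all $k\geq0$.
It is obtained from the kernels and images of the powers of $N$ by sums and intersections.
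We will use the following facts.

\begin{enumerate}[label=(S\arabic*)]
\item\label{S1} The perverse sheaf $\Sp P$ underlies a mixed Hodge module with $W_{w+k}=M_k$, and \eqref{eq:stalk} induces isomorphisms of mixed Hodge structures \cite[\S2]{Saito90}.
\item\label{S2} A polarization of $P$ induces a self-duality $S$ of $\Sp P$ for which $N$ is skew-adjoint, and $S(\cdot,N^k\cdot)$ polarizes the primitive part of $\Gr^M_k\Sp P$ \cite[\S5.2]{Saito88}.
\item\label{S3} For mixed Hodge modules $Q$ and $Q'$ on a variety, $\Hom(Q,Q')$ is the degree zero cohomology of their internal Hom, and so has a mixed Hodge structure, functorial in $Q$ and $Q'$ \cite[\S4]{Saito90}.
If both are pure with the same strict support, then evaluation at a general point of that support is a morphism of Hodge structures.
\item\label{S4} Inverse images do not increase weights and direct images do not decrease them \cite[\S4.5]{Saito90}.
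\end{enumerate}

\begin{lemma}\label{lem:key}
Let $\nu$ be a nilpotent element of the center of $\End(\Sp P)$.
Then $\nu M_k\subset M_{k-2}$ for all $k$.
\end{lemma}

\begin{proof}
Let $\mathcal E_i$ be the space of the endomorphisms $f$ of $\Sp P$ such that $fM_k\subset M_{k-i}$ for all $k$.
By Lemma~\ref{lem:central} every endomorphism commutes with $N$, so $\mathcal E_0=\End(\Sp P)$.
We have to prove that, for $i=0$ and $i=1$, if $\nu\in\mathcal E_i$ then $\nu\in\mathcal E_{i+1}$.

Decompose $\Gr^M\Sp P$ according to strict supports.
Every endomorphism of this perverse sheaf respects the decomposition, and it vanishes on a summand as soon as it vanishes at a general point of the support.
Fix a summand and let $V=\bigoplus V_k$ be its fiber at such a point, with real coefficients.
An element of $\mathcal E_i\otimes\R$ induces an endomorphism of $V$ of degree $-i$ commuting with $N$.
Let $\mathfrak a_i\subset\End(V)$ be the space of the endomorphisms so obtained, and let $\xi\in\mathfrak a_i$ be the one induced by $\nu$.
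Since $\nu$ is central, $\xi$ commutes with $\mathfrak a_i$.
It is enough to show that $\xi=0$.

The space $\mathcal E_i$ is the intersection of the kernels of the maps from $\mathcal E_0$ to $\Hom(M_k,\Sp P/M_{k-i})$.
By \ref{S3} it is a mixed Hodge substructure, and its maps to
\[
\Hom(\Gr^M_k,\Gr^M_{k-i})\subset\Hom(M_k,\Sp P/M_{k-i-1})
\]
are morphisms.
Thus $\mathfrak a_i$ is a Hodge substructure of $\End(V)$, and it is stable under conjugation by the Weil operator $C$ of $V$.
By \ref{S2} it is also stable under the transposition $f\mapsto f^t$ with respect to $S$.
Therefore $\eta=C^{-1}\xi^tC$ lies in $\mathfrak a_i$, and
\begin{equation}\label{eq:commute}
[\xi,\eta]=0.
\end{equation}

We now use the classical scalar product on a polarized $\mathfrak{sl}_2$-module (see \cite[\S6]{Schmid}).
Complete $N$ and the grading of $V$ to a representation of $\mathfrak{sl}_2$, with raising operator $\Lambda$.
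It commutes with $C$.
Let $\sigma$ be the Weyl element of $\mathrm{SL}_2(\R)$ which acts by
\[
\sigma(N^jv)=(-1)^j\frac{j!}{(k-j)!}N^{k-j}v\qquad\text{for $v\in V_k$ primitive}.
\]
Up to changing the signs of $S$ and $N$, fact \ref{S2} says that $S(v,CN^kv')$ is a scalar product on the primitive part of each $V_k$.
As $N$ is skew-adjoint, $\langle v,v'\rangle=S(v,\sigma Cv')$ is then a scalar product on $V$.
The adjoint of $\xi$ for this scalar product is $\xi^*=\sigma^{-1}\eta\sigma$.
Observe that $\eta$ has degree $-i$ and commutes with $N$, so it is a lowest weight vector of weight $-i$ in $\End(V)$.

If $i=0$, then $\eta$ is invariant under $\mathrm{SL}_2(\R)$, so $\xi^*=\eta$.
By \eqref{eq:commute} the nilpotent operator $\xi$ is normal, and hence zero.

If $i=1$, then $\eta$ is zero or generates a standard representation, so $\xi^*=\pm[\Lambda,\eta]$.
By \eqref{eq:commute} we get
\[
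\tr(\xi\xi^*)=\pm\tr\big(\xi[\Lambda,\eta]\big)=\pm\tr\big(\Lambda[\eta,\xi]\big)=0,
\]
and again $\xi=0$.
\end{proof}

We will combine this with an elementary observation.

\begin{lemma}\label{lem:two}
Let $N$ and $N'$ be nilpotent endomorphisms of an object of finite length in an abelian category, with monodromy filtrations $M$ and $M'$.
If $N'M_k\subset M_{k-2}$ and $NM'_k\subset M'_{k-2}$ for all $k$, then $M=M'$.
\end{lemma}

\begin{proof}
Denote the length by $\ell$ and let $k\geq1$.
We have $\ker N^k\subset M_{k-1}$ and $N^kM_{k-1}=M_{-k-1}$.
Since $N'^k$ maps $M_{k-1}$ into $M_{-k-1}$, we get
\[
\ell(\ker N'^k)\geq\ell(M_{k-1}\cap\ker N'^k)\geq\ell(M_{k-1})-\ell(M_{-k-1})=\ell(\ker N^k).
\]
By symmetry these are equalities.
Hence $\ker N'^k\subset M_{k-1}$ and $N'^kM_{k-1}=M_{-k-1}$.
It follows that $N'^k\colon\Gr^M_k\to\Gr^M_{-k}$ is injective, and so it is an isomorphism because both sides have the same length.
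Thus $M$ is the monodromy filtration of $N'$.
\end{proof}

We can now prove the local statement on which Theorem~\ref{thm:main} rests.

\begin{theorem}\label{thm:stalks}
Let $h\colon\Omega\to\Omega'$ be an inner equivalence between Euclidean open subsets of two varieties $X$ and $X'$.
Let $P$ and $P'$ be pure Hodge modules of the same weight $w$ on $X$ and $X'$, and let $\alpha\colon P|_\Omega\to h^*P'$ be an isomorphism of complexes of sheaves.
Then, for every $x\in\Omega$, the induced isomorphisms
\[
H^j(P_x)\simeq H^j(P'_{h(x)})\qquad\text{and}\qquad H^j_{\{x\}}(P)\simeq H^j_{\{h(x)\}}(P')
\]
preserve the weight filtrations.
\end{theorem}

\begin{proof}
The second assertion follows from the first one by Verdier duality.
For the first, we may assume that $x$ is not isolated and use the notation of the previous sections, with $x=0$ and $h(x)=0$.

We begin by expressing the weights of $P_0$ in terms of $M$, using the contraction argument of \cite{KL}.
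The perverse sheaf $\Sp P$ and its endomorphism $N$ are equivariant for the universal cover of $\C^*$, hence so is $Q_k=\Gr^M_k\Sp P$.
Since $\R_{>0}$ contracts $T$ to $o$, the restriction $H^j(T,Q_k)\to H^j(Q_k)_o$ is an isomorphism.
By \ref{S4}, its source has weights at least $w+k+j$ and its target has weights at most $w+k+j$, so both are pure.
Consequently $H^j(M_k)_o$ has weights at most $w+k+j$, and $H^j(\Sp P/M_k)_o$ has weights greater than $w+k+j$.
By \ref{S1} we obtain
\begin{equation}\label{eq:weights}
W_{w+k+j}H^j(P_0)=\operatorname{im}\big(H^j(M_k)_o\to H^j(\Sp P)_o\big),
\end{equation}
and the same holds for $P'$.

Use Proposition~\ref{prop:sp} to identify $T$ with $T'$ and $\Sp P\otimes\K$ with $\Sp P'\otimes\K$.
We get an object of the category $\mathcal B$ of Lemma~\ref{lem:perverse}, with coefficients in $\K$, endowed with two nilpotent endomorphisms $N$ and $N'$.
Their monodromy filtrations in $\mathcal B$ are $M\otimes\K$ and $M'\otimes\K$.
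The endomorphism algebra of this object is
\[
\End(\Sp P)\otimes\K=\End(\Sp P')\otimes\K,
\]
and both $N$ and $N'$ are central in it by Lemma~\ref{lem:central}.
In characteristic zero, the nilradical of the center of a finite-dimensional algebra commutes with field extensions.
Lemma~\ref{lem:key} applied to $P$ therefore shows that $N'$ lowers $M\otimes\K$ by two, and applied to $P'$ it shows that $N$ lowers $M'\otimes\K$ by two.
By Lemma~\ref{lem:two} the two filtrations coincide.
It follows from \eqref{eq:weights} that $\alpha_0\otimes\K$ preserves the weight filtrations, and hence so does $\alpha_0$.
\end{proof}

\section{End of the proof of Theorem~\ref{thm:main}}\label{sec:end}

In this section we pass from pure Hodge modules to constant sheaves, and we then deduce Corollary~\ref{cor:resolution}.

\begin{proof}[Proof of parts \ref{main1} and \ref{main4} of Theorem~\ref{thm:main}]
Let $d$ be the dimension of $X$.
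The intersection complexes $\IC_X$ and $\IC_{X'}$ are pure of weight $d$, and they correspond under $h$ by \cite{GM}.
We have natural isomorphisms of mixed Hodge structures
\[
IH^j(L)\simeq H^{j-d}(\IC_X)_0\ \text{ for }j<d,\qquad IH^j(L)\simeq H^{j-d+1}_{\{0\}}(\IC_X)\ \text{ for }j\geq d.
\]
Part \ref{main1} thus follows from Theorem~\ref{thm:stalks}.

In the situation of \ref{main4}, the cone $K$ of $\Q_X\to\IC_X[-d]$ has finite support, and its cohomology groups are quotients of sums of stalks of $\IC_X[-d]$.
Their weight filtrations are therefore preserved by $h$.
Consider the exact sequence
\[
H^{j-1}(X,K)\to H^j(X)\to IH^j(X),
\]
whose last term is pure of weight $j$.
For $k<j$, strictness shows that $W_kH^j(X)$ is the image of $W_kH^{j-1}(X,K)$.
For $k\geq j$ it is all of $H^j(X)$.
This proves \ref{main4}.
\end{proof}

For arbitrary singularities we need a notion which is stable under extensions.
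Consider the abelian category of triples $(V,V',\alpha)$, where $V$ and $V'$ are mixed Hodge structures and $\alpha\colon V\to V'$ is a linear isomorphism.
We call such a triple \emph{balanced} if, in each of its simple subquotients, the two Hodge structures are pure of the same weight.
Balanced triples are stable under subquotients and extensions, and they satisfy $\dim\Gr^W_kV=\dim\Gr^W_kV'$.
If $\alpha$ preserves the weight filtrations, then the triple is balanced.

We treat the global and the local case together.
In the global case $\Omega=X$ is compact and we set $\mathbf H^j=H^j(X,-)$.
In the local case $\Omega$ is a neighborhood of $0$ and we set $\mathbf H^j=H^j_{\{0\}}$; we then allow ourselves to shrink $\Omega$, and to shrink $X$ and $X'$ in the Zariski topology.
We call \emph{aligned pair} the data of objects $K$ of $D^b\MHM(X)$ and $K'$ of $D^b\MHM(X')$, together with an isomorphism of complexes of sheaves $K|_\Omega\simeq h^*K'$ which preserves the weight filtrations on the cohomology of every stalk.

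\begin{proposition}\label{prop:balanced}
For every aligned pair and every $j$, the triple formed by $\mathbf H^j(K)$ and $\mathbf H^j(K')$ is balanced.
\end{proposition}

\begin{proof}
We argue by induction on the dimension $m$ of the closure $Z$ of the support of $K$, the case of an empty support being trivial.
In the local case we first remove the irreducible components of $Z$ which miss $0$, and we do the same on $X'$.
Every triangle used below exists on both $X$ and $X'$, compatibly with $h$, and so gives a long exact sequence of triples.

The usual t-structure on constructible complexes lifts to $D^b\MHM(X)$ \cite[\S4.6]{Saito90}; we call the objects of its heart \emph{mixed sheaves}.
By truncation we may assume that $K$ and $K'$ are mixed sheaves.

Let $U$ be the set of the points of $Z$ near which $Z$ is a topological manifold of dimension $2m$ and $K|_Z$ is locally constant.
It is open in $Z$, and it is a union of connected strata of any Whitney stratification adapted to $K$.
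Hence $U$ is Zariski open in $Z$, and $\dim(Z\smallsetminus U)<m$.
Its definition is topological, so $h$ maps $U\cap\Omega$ onto $U'\cap\Omega'$.
The induction hypothesis applies to the restriction of the pair to $Z\smallsetminus U$.
We may thus assume that $K=u_!F$, where $u\colon U\to X$ is the inclusion and $F$ is locally constant.

Let $v\colon U^\circ\to U$ be a smooth dense Zariski open subset on which $F$ is a variation of mixed Hodge structure.
Its complement has real codimension at least two in the manifold $U$, so it does not disconnect $U$ locally.
Therefore $F=v_*v^*F$ as mixed sheaves, and the mixed subsheaves $v_*W_kv^*F$ are locally constant.
They correspond under $h$ to the analogous subsheaves on $U'$, since they do so on the dense subset $U^\circ\cap h^{-1}(U'^\circ)$ of $U\cap\Omega$.
Passing to the graded pieces, we may assume that $v^*F$ and $v'^*F'$ are pure of the same weight $k$.

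Let $P$ and $P'$ be the pure Hodge modules of weight $k+m$ obtained from these variations by intermediate extension.
Since $U$ is a topological manifold, we have $P|_U=F[m]$.
Thus the perverse sheaf $P$ is the image of
\[
{}^p\mathcal H^0\big(u_!F[m]\big)\longrightarrow{}^p\mathcal H^0\big(Ru_*F[m]\big).
\]
By Lemma~\ref{lem:perverse}, the given isomorphism extends to an isomorphism $P|_\Omega\simeq h^*P'$, and by Theorem~\ref{thm:stalks} this pair is aligned.
Consider the triangle
\[
K[m]\longrightarrow P\longrightarrow P|_{Z\smallsetminus U}\xrightarrow{\ +1\ }.
\]
The induction hypothesis applies to its third term.
For the middle term, the isomorphism $\mathbf H^j(P)\simeq\mathbf H^j(P')$ preserves the weight filtrations.
Indeed, in the global case both sides are pure of weight $k+m+j$, and in the local case this is Theorem~\ref{thm:stalks}.
The long exact sequence concludes the proof.
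\end{proof}

\begin{proof}[Proof of parts \ref{main2} and \ref{main3} of Theorem~\ref{thm:main}]
The extensions by zero of the constant sheaves on $X\smallsetminus Y$ and $X'\smallsetminus Y'$ form an aligned pair, as all their stalks are pure of weight zero.
The global case of Proposition~\ref{prop:balanced} gives \ref{main3}.
The local case, applied to $\Q_X$ and $\Q_{X'}$, gives \ref{main2}, because $H^{j+1}_{\{0\}}(\Q_X)$ is the reduced cohomology of $L$ in degree $j$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:resolution}]
A homeomorphism between complex varieties maps irreducible components to irreducible components \cite[Lemma~A8]{GL}.
The components $T_v$ of $T$ correspond to the $\mathcal L$-divisors $D_v=(T_v\smallsetminus\{o\})/\C^*$, and some of the $D_v$ have a common point if and only if the corresponding $T_v$ meet outside of $o$.
This gives the first two invariants of \ref{cor1}, by Theorem~\ref{thm:cone}.

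For a sufficiently divisible $r$, the quotient of $T_v$ by the group $\mu_r$ of $r$-th roots of unity is the affine cone over a projective embedding of $D_v$.
The group $\mu_r$ acts trivially on $IH^*(T_v)$, since it lies in the connected group $\C^*$.
Hence $IH^*(T_v)$ is the intersection cohomology of this affine cone.
By the hard Lefschetz theorem, as in \cite{KL}, we get
\[
\dim IH^j(T_v)=\dim IH^j(D_v)-\dim IH^{j-2}(D_v)\qquad\text{for }j\leq\dim D_v.
\]
With Poincar\'e duality, this shows that the topology of $T_v$ determines the intersection Betti numbers of $D_v$, and proves \ref{cor1}.

Let $\widetilde X$ be a good resolution of an isolated singularity.
There is an exact sequence
\[
H^j_E(\widetilde X)\to H^j(E)\to H^j(L)\to H^{j+1}_E(\widetilde X),
\]
where $H^j_E(\widetilde X)$ has weights at least $j$ and vanishes for $j=0$.
Thus $W_kH^j(E)\simeq W_kH^j(L)$ if $k<j$ or $k=0$.
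Since $W_0H^*(E)$ is the cohomology ring of the dual complex of $E$, part \ref{cor2} follows from Theorem~\ref{thm:main}.\ref{main1}.

Finally, let $w_L(t)=\sum_{j,k}(-1)^j\dim\Gr^W_kH^j(L)\,t^k$.
For a nonempty set $I$ of components of $E$, let $E_I^\circ$ be the set of the points which lie on exactly those components, and define $w_I(t)$ in the same way from $H^*_c(E_I^\circ)$.
If $u$ is the inclusion of $\widetilde X\smallsetminus E$, then $H^*(L)=H^*(E,Ru_*\Q)$, and $R^ju_*\Q$ restricts on $E_I^\circ$ to a sum of $\binom{|I|}{j}$ copies of $\Q(-j)$.
Hence
\[
w_L(t)=\sum_I(1-t^2)^{|I|}\,w_I(t).
\]
The integer in \ref{cor3} is the value of $w_L(t)/(1-t^2)$ at $t=1$, and so it is determined by the inner geometry.
\end{proof}

\end{document}
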